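\documentclass[onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{define}{Definition}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cD}{{\cal D}}
\newcommand{\poly}{\mathop{\rm poly}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\fin}{\hfill$\blacksquare$\par}

\begin{document}
\title{Secure computation with noise linear in the input length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Secure list decoding and string commitment bind a party to $n$ bits with
$O(n)$ uses of a noisy channel. We show that, when the parties can exchange
qubits, the same order of noise suffices to compute an arbitrary function of
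these bits securely. For any fixed number of parties, every function of $n$
input bits can be computed with $O(n)+\poly(\kappa)$ uses of any nontrivial
discrete memoryless channel, or with that many oblivious transfers, whatever
its circuit size is. The protocol has composable security with abort, with
error $2^{-\kappa}$, against an unbounded malicious coalition of all parties
but one. Its size is polynomial in the circuit size and $\kappa$. The main
ingredient is a multiplication of authenticated shares that consumes no
correlated randomness. We also prove a matching converse. For two parties who
compare their bids, it shows that the least entropy
$H(U_1|U_2)+H(U_2|U_1)$ of a sufficient source is $(1+o(1))n$.
\end{abstract}
\begin{IEEEkeywords}
secure computation; noisy channel; commitment; oblivious transfer complexity;
quantum communication
\end{IEEEkeywords}

\section{Introduction}\label{S1}
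Looking for cryptography without computational assumptions, Cr\'epeau and
Kilian \cite{CK} showed that channel noise can protect two distrustful parties
from each other. Winter, Nascimento, and Imai \cite{WNI} determined the rate at
which a channel yields commitment. Motivated by auctions, Hayashi \cite{H19}
introduced secure list decoding, converted it to bit commitment, and later
attained the commitment capacity in this way \cite{H22}. Thus, binding a party
to $n$ hidden bits costs $\Theta(n)$ channel uses.

However, commitment is only the first step of an application. Consider the
following auction.
\begin{description}
\item[(i)] (Bidding) The players fix their bids, which have $n$ bits in total.
\item[(ii)] (Evaluation) An agreed rule determines the allocation and the
prices. The rule may solve a hard optimization problem, so that its circuit
size $T$ is much larger than $n$.
\end{description}
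The players need three guarantees.
\begin{description}
\item[(a)] An accepted result follows the rule.
\item[(b)] No coalition learns more than its own results.
\item[(c)] No bid can be changed later or made to depend on the hidden bids.
\end{description}
Opening commitments violates (b). Hence, the task requires secure computation,
and the basic question is how much noise it needs.

Since every nontrivial channel yields oblivious transfer (OT) at a constant
rate \cite{IKOPSW,KMPS}, this question is usually posed for the number of OTs.
Kilian \cite{Kil} showed that OT suffices for every function. Ishai,
Prabhakaran, and Sahai \cite{IPS} reduced the leading cost to $O(T)$ OTs. For
arbitrary two-party Boolean functions and passive adversaries, the paper
\cite{BIKK} obtained $\tilde O(2^{n/3})$ OTs, or $2^{\tilde O(\sqrt n)}$ bits of
correlated randomness, and the paper \cite{NPP} obtained bounds exponential in
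the information complexity. The known lower bounds for statistical security are
linear in $n$. For the related model of private simultaneous messages, a recent
preprint \cite{PSM} reaches $2^{O(\log^2 n)}$; see also \cite{CDS} for
conditional disclosure of secrets with quantum messages. With quantum
communication, commitments can replace OTs \cite{BBCS,Unruh}, but their number
still grows with $T$. Moreover, neither OTs nor commitments can be extended
without computational assumptions, even by quantum protocols
\cite{Beaver,WW,WTHR}. So the demand of the circuit cannot be met by stretching
a small supply.

In this paper, we answer the question for parties with quantum links. Every
function can be computed with $O(n)+\poly(\kappa)$ channel uses or OTs, by a
protocol of size $\poly(T,\kappa)$, and the order $n$ is optimal. That is, up to
a constant factor, Step (ii) needs no more noise than Step (i). To our
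knowledge, this is the first linear bound for general functions. It is also the
first efficient protocol for general circuits, secure against an unbounded
dishonest majority, whose OT cost does not grow with the circuit.

The parties hold additive shares of each wire value and of its authentication
tags, as in \cite{SPDZ}. To multiply two values, they use their shares to
displace one quantum register around a closed loop. The register returns to its
original state, and the product is left in a phase. The register is so mixed
that one look at it tells nothing. To read a displacement, a cheater must act on
the register both before and after it, and the first action is detected before
the displacement is applied. Hence, the same register and the same keys serve
for exponentially many gates. The closed loop on a mixed register is borrowed
from geometric phase gates \cite{SM}, and is close in spirit to catalytic
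computation \cite{BCKLS}. Secret stabilizer checks and the reuse of their keys
come from quantum authentication \cite{BCGST,Port}. Our contribution is a way to
combine them among parties none of whom trusts another or knows the code.

Section \ref{S2} formulates the problem, and Section \ref{S3} defines the
quantities used in our bounds. Section \ref{S4} states the results.
Sections \ref{S5} and \ref{S6} prove the converse and direct parts.

\section{Problem setting}\label{S2}
\subsection{Intuitive description}
There are $N\ge2$ parties. Party $i$ has an input $m_i\in\{0,1\}^{n_i}$ and
should obtain $f_i(m_1,\ldots,m_N)$. We put $f=(f_1,\ldots,f_N)$ and
$n=\sum_in_i$. The size $T$ of a circuit for $f$ counts its input bits, its
output bits, and its AND, XOR, and NOT gates.

Each pair of parties has a private, authenticated, noiseless quantum link,
which also carries classical messages. When $N\ge3$, a classical broadcast
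channel is available as well. This communication is free. We count the use of
one of the following classical \emph{resources}.
\begin{itemize}
\item A discrete memoryless channel $W$ from ${\cal X}$ to ${\cal Y}$ between
each pair of parties.
\item OT, in which one party inputs two bits, and another party selects one of
them and receives it.
\item A source, which gives $U_i$ to party $i$ according to a fixed joint
distribution.
\end{itemize}
A protocol prescribes a fixed order of messages and resource calls. Its
\emph{size} is the total size of the circuits run by the honest parties. Any
proper subset of the parties, fixed in advance, may be corrupted. Corrupted
parties deviate arbitrarily and have unlimited quantum memory and computing
power. As usual without an honest majority, they may stop the protocol.

\subsection{Simulation-based description}
We express (a), (b), and (c) by quantum universal composability \cite{Unruh}.
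An \emph{attacker} is an interactive quantum machine. It chooses the honest
inputs, plays all corrupted parties, schedules the delivery of messages, sees
the honest outputs, and finally outputs one bit.

In the \emph{real experiment}, the attacker interacts with the honest parties
and the resources. In the \emph{ideal experiment}, the honest inputs go to a
trusted party, and all other communication of the attacker goes to a
\emph{simulator}. The simulator is told when an honest input has arrived. It
submits classical inputs for the corrupted parties once, receives their outputs,
and then decides which honest parties receive theirs.

\begin{define}
A protocol \emph{$\epsilon$-securely computes} $f$ when the following hold.
\begin{description}
\item[(A)] Correctness condition. When all parties follow the protocol, for
every input all of them obtain the correct outputs with probability at least
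$1-\epsilon$.
\item[(B)] Simulation condition. For every proper set of corrupted parties,
there is a simulator such that, for every attacker, the probabilities of the
final bit $1$ in the two experiments differ by at most $\epsilon$.
\end{description}
The same definition applies to randomized $f$. \hfill$\square$
\end{define}

\subsection{Relation to oblivious transfer}
We use three known results on reductions. They are needed only to pass from a
source to OTs and channels.

\begin{proposition}[\cite{Unruh}]\label{P1}
If a call to a trusted party is replaced by an $\epsilon'$-secure protocol, the
error increases by at most $\epsilon'$. A classical protocol that is
statistically secure in the above sense against classical attackers is equally
secure against quantum attackers. \hfill$\square$
\end{proposition}

\begin{proposition}[\cite{IPS}]\label{P2}
For fixed $N$, a circuit of size $s$ and depth $D$ is $2^{-\kappa}$-securely
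computed by a classical protocol of size $\poly(s,\kappa)$ with
$O(s)+\poly(\kappa,D,\log s)$ OTs. \hfill$\square$
\end{proposition}

Delete, one at a time, the inputs of $W$ whose output distribution is a mixture
of those of the other inputs. We call $W$ \emph{nontrivial} when two of the
remaining output distributions have intersecting supports. These are exactly the
channels with positive commitment capacity \cite{WNI}.

\begin{proposition}[\cite{CMW,IKOPSW,KMPS}]\label{P3}
For a fixed nontrivial $W$, $m$ parallel OTs, in either direction, are
$2^{-\kappa}$-securely computed by a classical protocol of size
$\poly(m,\kappa)$ with $O(m)+\poly(\kappa)$ uses of $W$. \hfill$\square$
\end{proposition}

\section{Information quantities}\label{S3}
Logarithms have base $2$, and $H$ and $I$ denote von Neumann entropy and mutual
information. In this section $N=2$. Run a protocol honestly on independent
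uniform inputs, and let $U_i$ list everything that party $i$ gives to or
receives from the resources. Following \cite{WW}, we measure the resources by
\begin{align}
\Delta:=H(U_1|U_2)+H(U_2|U_1).
\end{align}
In one OT, each party's data are determined by the other's data and one more
bit. Hence,
\begin{align}
\Delta\le 2m\ \hbox{ for $m$ OTs},\qquad
\Delta\le m\log(|{\cal X}||{\cal Y}|)\ \hbox{ for $m$ uses of $W$}.\label{E1}
\end{align}

We call $f:\{0,1\}^k\times\{0,1\}^k\to\{0,1\}$ \emph{$\gamma$-separated} when,
for every $x$, there is a distribution $\mu_x$ such that
\begin{align}
\Pr_{y\sim\mu_x}[f(x',y)\ne f(x,y)]\ge\gamma\quad\hbox{for all }x'\ne x,
\label{E2}
\end{align}
and the same holds with the two arguments exchanged. The comparison ``$x\ge y$''
of two integers is $\frac12$-separated. To see this, take $\mu_x$ uniform on
$\{x,x+1\}$ and $\mu_y$ uniform on $\{y-1,y\}$, omitting points out of range.
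With uniform distributions, the inner product is $\frac12$-separated. Also, by
Hoeffding's inequality and the union bound, almost all Boolean functions are
$\frac13$-separated.

\section{Main results}\label{S4}
\begin{thm}\label{T1}
Let $f$ be $\gamma$-separated with $n=2k$ input bits, and let both parties
receive its value. Every protocol that $\epsilon$-securely computes $f$
satisfies
\begin{align}
\Delta\ge\Big(1-\sqrt{2\epsilon}-\frac{4\epsilon}{\gamma}\Big)n-8.\label{E3}
\end{align}
\hfill$\square$
\end{thm}

\begin{thm}\label{T2}
For all $N,n_1,\ldots,n_N$, and $\lambda\ge1$, there is a source with
$O(N^2(n+N\lambda))$ bits per party from which every $f$ with a circuit of size
$T$ is $\epsilon$-securely computed, where
\begin{align}
\epsilon=18(N+1)^3(T+N\lambda)\,2^{-\lambda/2}.\label{E4}
\end{align}
The protocol has size $\poly(N,T,\lambda)$. Its quantum part uses only Clifford
operations and Pauli measurements on $O(N\lambda)$ qubits. For $N=2$, the source
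satisfies $\Delta\le n+26\lambda$. \hfill$\square$
\end{thm}

The next theorem is our main result.

\begin{thm}\label{T3}
Fix $N$. Every function $f$ of $n$ input bits is $2^{-\kappa}$-securely computed
with
\begin{align}
O(n)+\poly(\kappa)
\end{align}
OTs, where the constants depend only on $N$. When $f$ has a circuit of size $T$,
the protocol has size $\poly(T,\kappa)$. All OTs can be used before $f$ and the
inputs are chosen. \hfill$\square$
\end{thm}

Theorem \ref{T3} does not conflict with the impossibility of extending OT,
because every wire carries a function of the same $n$ bits. A circuit for many
independent OTs has many input bits.

\begin{corollary}\label{C1}
For every fixed nontrivial channel $W$, Theorem \ref{T3} holds with uses of $W$
in place of OTs, and with constants that depend on $N$ and $W$. \hfill$\square$
\end{corollary}
\begin{IEEEproof}
Proposition \ref{P3} supplies OTs on random inputs in one batch for each pair of
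parties. Each later OT is obtained from one of them by the usual one-time-pad
reduction \cite{BBCS}. Then, we apply Proposition \ref{P1}.
\end{IEEEproof}

\begin{corollary}\label{C2}
Fix $\gamma>0$ and a nontrivial $W$. Consider $\gamma$-separated functions with
$n\to\infty$, and let $\kappa\to\infty$ with $\kappa=n^{o(1)}$. For
$2^{-\kappa}$-secure computation, the least number of OTs and the least number
of uses of $W$ are both $\Theta(n)$. If the functions have circuits of size
$2^{o(n)}$, the least $\Delta$ of a sufficient source is $(1+o(1))n$.
\hfill$\square$
\end{corollary}
\begin{IEEEproof}
The lower bounds follow from \eqref{E1} and \eqref{E3}. The upper bounds follow
from Theorem \ref{T3}, Corollary \ref{C1}, and Theorem \ref{T2} with
$\lambda=O(\kappa+\log T)=o(n)$.
\end{IEEEproof}

\section{Proof of converse theorem}\label{S5}
As in \cite{WW,WTHR}, we hand the memory of the resources to one party. We show
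that this party then knows the other's input, although it knew almost nothing
about it before.

\noindent{\bf Step 1}: Purification.

\noindent Let each party prepare its input register in the uniform
superposition, use it only as a control, and run the protocol isometrically.
Party $i$ keeps an untouched copy of $U_i$ in the computational basis. Dilate
each resource call by copying its inputs and outputs into a system $E$. The
final state is pure on $A_1A_2E$, where $A_i$ is everything held by party $i$,
and $E$ is a copy of $(U_1,U_2)$. Let $M_i$ be the outcome of measuring the
input register of party $i$.

Conditionally on $M_1$, the state is still pure. Hence,
\begin{align}
I(M_1;E|A_2)&=H(E|A_2)-H(E|A_2M_1)\nonumber\\
&=H(E|A_2)+H(E|A_1M_1)\le H(E|A_2)+H(U_2|U_1).
\end{align}
The inequality is data processing, in which we keep only the measured copy of
$U_1$. We add the symmetric inequality. Since purity gives
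$H(E|A_1)+H(E|A_2)=0$, we obtain
\begin{align}
I(M_1;E|A_2)+I(M_2;E|A_1)\le\Delta.\label{E5}
\end{align}

\noindent{\bf Step 2}: Evaluation of $H(M_1|A_2)$.

\noindent Consider the attacker that gives party 1 a uniform input and runs the
purified party 2. In the ideal experiment, $A_2$ is produced from one classical
bit and systems independent of $M_1$. So $H(M_1|A_2)\ge k-1$ there. The real and
ideal states on $M_1A_2$ have trace distance at most $\epsilon$. Thus, their
conditional entropies differ by at most $2\epsilon k+2$ \cite{Winter}, and the
real state satisfies
\begin{align}
H(M_1|A_2)\ge(1-2\epsilon)k-3.\label{E6}
\end{align}

\noindent{\bf Step 3}: Evaluation of $H(M_1|A_2E)$.

\noindent Now let the attacker run the purified party 1. Let $M'$ be the input
submitted by the simulator, with $M'=\bot$ if there is none. Its distribution
does not depend on the input of party 2. Since the input register is only a
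control, conditioning on $M_1=x$ is the same as running party 1 honestly on $x$.
For every input $y$ of party 2, Conditions (A) and (B) give
\begin{align}
\Pr[M'=\bot\hbox{ or }f(M',y)\ne f(x,y)\,|\,M_1=x]\le2\epsilon.
\end{align}
Averaging over $y\sim\mu_x$ and using \eqref{E2}, we obtain
$\Pr[M'\ne M_1]\le2\epsilon/\gamma$.

For a uniform input of party 2, the real and ideal states of $A_1$ have trace
distance at most $\epsilon$. The system $A_2E$ purifies the real one. By
Uhlmann's theorem, a measurement on $A_2E$ reproduces the ideal state of $A_1M'$
within trace distance $\sqrt{2\epsilon}$. This measurement guesses $M_1$ with
error at most $\sqrt{2\epsilon}+2\epsilon/\gamma$. Fano's inequality gives
\begin{align}
H(M_1|A_2E)\le(\sqrt{2\epsilon}+2\epsilon/\gamma)k+1.\label{E7}
\end{align}
By \eqref{E6}, \eqref{E7}, and $\gamma\le1$, the first term of \eqref{E5} is at
least $(1-\sqrt{2\epsilon}-4\epsilon/\gamma)k-4$. By symmetry, so is the second.
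This proves Theorem \ref{T1}.\fin

\section{Proof of direct theorems}\label{S6}
\subsection{Preparation}
Let $\bF$ be the field with $q=2^\lambda$ elements. Let $\tr:\bF\to\bF_2$ be its
trace, and put $\chi(a)=(-1)^{\tr a}$ and $d=2N+1$. The register $R$ has the
basis $\{|z\rangle\}_{z\in\bF^d}$ and the Fourier basis
$|\hat y\rangle=q^{-d/2}\sum_z\chi(y\cdot z)|z\rangle$. For $a,b\in\bF^d$, define
$\sX(a)|z\rangle=|z+a\rangle$ and $\sZ(b)|z\rangle=\chi(b\cdot z)|z\rangle$.
These operators are real symmetric involutions, and
\begin{align}
\sZ(b)\sX(a)\sZ(b)\sX(a)=\chi(a\cdot b)I.\label{E8}
\end{align}

For $s\in\bF^d$, the \emph{$\sZ$-value along $s$} is the projective measurement
with outcome $s\cdot z$ on $|z\rangle$. The \emph{$\sX$-value along $s'$} has
outcome $s'\cdot y$ on $|\hat y\rangle$. They commute when $s\cdot s'=0$. The
operator $\sX(a)$ adds $s\cdot a$ to the former and preserves the latter. The
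operator $\sZ(b)$ adds $s'\cdot b$ to the latter and preserves the former.

\begin{define}[Dealer $\cD$]
Party $i$ gives the dealer $\lceil n_i/\lambda\rceil$ \emph{masks} $r\in\bF$. An
honest party chooses them uniformly. The dealer draws independent uniform
$\alpha\in\bF^N$, $\Gamma\in\bF^{N\times N}$, and $p_i,p_i'\in\bF^d$ for
$i=1,\ldots,N$. Put $\alpha_0=1$ and $\Gamma'_{ij}=\Gamma_{ij}+\alpha_i\alpha_j$.
In $\bF^d=\bF\times\bF^N\times\bF^N$, define
\begin{align}
g&=(1,\alpha,0),& s_i&=(\alpha_i,\ {\bf 1}_i,\ (\Gamma_{ij})_j),&
\tau_i&=s_i\cdot\textstyle\sum_{j>i}p_j,\\
g'&=(1,0,\alpha),& s_i'&=(\alpha_i,\ (\Gamma'_{ji})_j,\ {\bf 1}_i),&
\tau_i'&=s_i'\cdot\textstyle\sum_{j>i}p_j',
\end{align}
where ${\bf 1}_i$ is the $i$-th unit vector. For $v\in\bF$, define the matrix
\begin{align}
\Lambda(v)=(v\alpha_k\alpha_l)_{0\le k,l\le N}.
\end{align}
A \emph{sharing} of $v$ is a list of matrices $u_1,\ldots,u_N$ with sum
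$\Lambda(v)$. The dealer draws independent uniform sharings of $1$ and of every
mask. Party $i$ receives its shares and $s_i,s_i',p_i,p_i',\tau_i,\tau_i'$.
\hfill$\square$
\end{define}

Since the characteristic is two, for all $i,j$ we have
\begin{align}
s_i\cdot g=0,\qquad s_i'\cdot g'=0,\qquad s_i\cdot s_j'=0,\qquad g\cdot g'=1.
\label{E9}
\end{align}
We need three lemmas, which are proved in Sections \ref{S6E} and \ref{S6F}.

\begin{lem}\label{L1}
Fix a party $h$ and the masks. Let $\omega$ be the data given by $\cD$ to all the
other parties. Its distribution does not depend on the masks. Conditionally on
$\omega$, the following hold.
\begin{description}
\item[(i)] The key $K:=(\alpha_h,\Gamma_{hh})$ is uniform on $\bF^2$ and
independent of $(p_h,p_h')$. The values $s_j\cdot p_h$ and $s_j'\cdot p_h'$ for
$j<h$ are determined, and $(p_h,p_h')$ is uniform subject to them.
\item[(ii)] For every $e'\in\bF^d$, either $\Pr_K[s_h'\cdot e'=0]\le1/q$, or
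$s_h'\cdot e'=g\cdot e'=0$ for every $K$. For every $e\in\bF^d$, either
$\Pr_K[s_h\cdot e=0]\le1/q$, or $s_h\cdot e=g'\cdot e=0$ for every $K$.
\end{description}
\hfill$\square$
\end{lem}

\begin{lem}\label{L2}
Let ${\cal S},{\cal S}'\subset\bF^d$ be mutually orthogonal subspaces. Applying
$\sX(p)\sZ(p')$ with an unrecorded uniform
$(p,p')\in{\cal S}^\perp\times{\cal S}'^\perp$ is the channel
$\rho\mapsto\sum_P\Tr(P\rho)P/\Tr P$. Here $P$ runs over the joint
eigenprojections of the $\sZ$-values along ${\cal S}$ and the $\sX$-values along
${\cal S}'$. \hfill$\square$
\end{lem}

\begin{lem}\label{L3}
For fixed $N$, the dealer $\cD$ is $2^{1-\lambda}$-securely computed by a
protocol of size $\poly(n,\lambda)$ with $O(n)+\poly(\lambda,\log n)$ OTs.
\hfill$\square$
\end{lem}

\subsection{Construction of the protocol}
After calling $\cD$, the parties proceed as follows. A party whose test fails
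sends nothing further and has no output.

\noindent{\bf (1) Input.} Each party cuts its input into blocks $m\in\bF$, using
a fixed basis over $\bF_2$. It broadcasts $m+r$, with a separate mask $r$ for
each block. Every party adds $m+r$ times its share of $1$ to its share of $r$.
This gives a sharing of $m$. A party continues only after it has received all
broadcasts.

\noindent{\bf (2) Preparation of $R$.} Party 1 creates $R$ in the state
$|0\rangle$, and $R$ visits parties $1,\ldots,N$ in order. Party $i$ applies
$\sX(p_i)\sZ(p_i')$. It then measures the $\sZ$-value along $s_i$ and the
$\sX$-value along $s_i'$. It adds $\tau_i$ and $\tau_i'$ to the respective
outcomes, and stores the results as $\sigma_i$ and $\sigma_i'$. This step is done
only once.

\noindent{\bf (3) Product subroutine.} Suppose that party $i$ holds
$a_i,b_i\in\bF^d$, where $\sum_ia_i=ag$ and $\sum_ib_i=bg'$ for some
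$a,b\in\bF$. Party 1 prepares $q^{-1/2}\sum_{c\in\bF}|c\rangle^{\otimes N}$ on
registers $C_1,\ldots,C_N$, and sends $C_i$ to party $i$. Then $R$ makes four
laps through parties $1,\ldots,N$.
\begin{itemize}
\item In laps 1 and 3, party $i$ tests that the $\sX$-value along $s_i'$ is
$\sigma_i'$. It then applies $\sX(ca_i)$, controlled by the basis value $c$ of
$C_i$.
\item In laps 2 and 4, party $i$ tests that the $\sZ$-value along $s_i$ is
$\sigma_i$. It then applies $\sZ(b_i)$.
\end{itemize}
Finally, party $i$ measures $C_i$ in the Fourier basis and obtains $o_i\in\bF$.
We will see that $\sum_io_i=ab$.

\noindent{\bf (4) Evaluation.} Affine operations on shared values are done
locally, with the sharing of $1$ for constants. To multiply $v$ and $w$, the
parties do the following for each $0\le k,l\le N$. Row $k$ of $\Lambda(v)$ is
$v\alpha_k(1,\alpha)$, and row $l$ of $\Lambda(w)$ is $w\alpha_l(1,\alpha)$. By
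inserting $N$ zeros into these rows of their shares, the parties obtain additive
shares of $v\alpha_kg$ and $w\alpha_lg'$. They run (3) and take $o_i$ as entry
$(k,l)$ of the new share. Since $(v\alpha_k)(w\alpha_l)$ is entry $(k,l)$ of
$\Lambda(vw)$, the result is again a sharing, with all its tags.

Each bit of a block $m$ has the form
$\tr(\theta m)=\sum_{j=0}^{\lambda-1}\theta^{2^j}m^{2^j}$ with a public $\theta$.
So $\lambda-1$ squarings give sharings of all its bits. The parties then evaluate
the Boolean circuit in $\bF_2\subset\bF$.

\noindent{\bf (5) Output.} For each output wire of party $i$, the other parties
send it entries $(0,0)$ and $(0,i)$ of their shares. Party $i$ adds its own
entries and obtains a pair $(v',v'')$. It tests $v''=\alpha_iv'$. If all its
tests pass, it outputs the values $v'$.

There are at most $2T+N\lambda$ multiplications. Hence, each party makes at most
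\begin{align}
S:=9(N+1)^2(T+N\lambda)\label{E10}
\end{align}
tests.

\subsection{Proof of Theorem \ref{T2}}
We first prove the theorem with $\cD$ in place of a source, so that corrupted
parties may choose their masks. Step 1 shows Condition (A). For Condition (B), we
single out one honest party $h$. Steps 2 and 3 rewrite its behavior without
changing anything visible outside it. Step 4 removes its key at a small cost, and
Step 5 gives the simulator.

\noindent{\bf Step 1}: Correctness.

\noindent By \eqref{E9}, all measurements in (2) commute. The operators applied
after party $i$ shift its two values by $\tau_i$ and $\tau_i'$. Thus, after (2),
$R$ has the values $(\sigma_i,\sigma_i')$ for every $i$.

In (3), fix the common value $c$. A complete lap applies $\sX(cag)$ or
$\sZ(bg')$, which preserves all these values by \eqref{E9}. Within a lap, the
applied operators commute with the tested values. Hence, every test passes and
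disturbs nothing. By \eqref{E8} and $g\cdot g'=1$, the four laps multiply the
state by $\chi(cab)$. Therefore, $R$ is restored, and $C_1\cdots C_N$ is in the
state $q^{-1/2}\sum_c\chi(cab)|c\rangle^{\otimes N}$. Its Fourier outcomes always
satisfy $\sum_io_i=ab$. So every wire is shared correctly, and Condition (A)
holds without error.

\noindent{\bf Step 2}: Purification of $R$.

\noindent Consider the time when $h$ has received all broadcasts in (1). We
condition on $\omega$, the masks, and the broadcasts. The input block of a
corrupted party is defined as its broadcast plus its mask. Thus, every wire has a
fixed \emph{true value}. Nothing sent by $h$ so far depends on $K$, $p_h$, or
$p_h'$. Hence, these variables have the distribution in Lemma \ref{L1}(i),
independently of the state outside $h$.

Party $h$ uses $(p_h,p_h')$ only once. Apply Lemma \ref{L2} to the spans of
$\{s_j\}_{j<h}$ and $\{s_j'\}_{j<h}$. It shows that this use is equivalent to the
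following operation. Party $h$ measures the incoming register along these vectors
and discards it. It adds the known values $s_j\cdot p_h$ and $s_j'\cdot p_h'$ to
the outcomes. It then prepares a new $R$ in the state $P/\Tr P$, where $P$ is the
joint eigenprojection with the resulting labels. For $h=1$, we have $P=I$.

We realize this state by the normalization of $(P\otimes I)|\Phi\rangle$ on
$RR'$, where $|\Phi\rangle=q^{-d/2}\sum_z|z\rangle|z\rangle$. The new register
$R'$ stays with $h$ forever. Each projection $Q$ of $h$'s own measurement in (2)
is real symmetric and commutes with $P$. Therefore,
$(QP\otimes I)|\Phi\rangle=(P\otimes Q)|\Phi\rangle$, and $h$ may make this
measurement on $R'$ instead. We let $h$ apply
$\sX(\sum_{j>h}p_j)\sZ(\sum_{j>h}p_j')$ to $R'$ before measuring. Then the
outcomes are $(\sigma_h,\sigma_h')$ themselves.

Define the Bell basis $|e,e'\rangle=(\sX(e)\sZ(e')\otimes I)|\Phi\rangle$ of
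$RR'$. Here $e$ is the sum of the computational labels of $R$ and $R'$, and $e'$
is the sum of their Fourier labels. Since $R'$ retains the values
$(\sigma_h,\sigma_h')$, the tests of $h$ in (3) are equivalent to the two-outcome
projective tests
\begin{align}
s_h'\cdot e'=0\quad\hbox{(laps 1 and 3)},\qquad
s_h\cdot e=0\quad\hbox{(laps 2 and 4)}.\label{E11}
\end{align}
The state of $RR'$ after a failure is irrelevant, because $h$ then releases
neither register. Since $s_h\cdot s_h'=0$, the initial measurement of $R'$
commutes with both tests in \eqref{E11}. Its outcomes are no longer used, and
nothing else acts on $R'$. Hence, we omit this measurement. The action of $h$ in
(2) is now independent of $K$.

\noindent{\bf Step 3}: Conversion of the secret values into phases.

\noindent For a wire with true value $v$, define the \emph{offset} of $h$ as
$\tilde u=u_h+\Lambda(v)$. For a sharing made by $\cD$, it equals
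$\sum_{j\ne h}u_j$, which is determined by $\omega$. The local operations act on
offsets exactly as they act on shares. In a call of (3), let $a$ and $b$ be
defined by the true values. Then
\begin{align}
a_h=ag+\tilde a,\qquad b_h=bg'+\tilde b,
\end{align}
where $\tilde a$ and $\tilde b$ are obtained from rows of the offsets by
inserting zeros. The corresponding entry of the new offset is $o_h+ab$. These
relations hold however the other parties behave.

We now let $h$ also apply to $R'$ the controlled operator $\sX(cag)$ in laps 1
and 3, and $\sZ(bg')$ in laps 2 and 4. These operators shift $e$ by a multiple of
$g$, or $e'$ by a multiple of $g'$. By \eqref{E9}, they commute with the tests
\eqref{E11}. They also commute with the displacements of $R$ and with everything
done outside $h$. So we may postpone them, in their original order, until just
before the measurement of $C_h$. If that point is never reached, they have no
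visible effect. Otherwise, by \eqref{E8}, their product is the identity on $R'$
times the phase $\chi(cab)$ on $C_h$. Its only effect is to change the Fourier
outcome from $o_h$ to $o_h+ab$. That is, $h$ now measures the new offset
directly.

On $|e,e'\rangle$, the operator $\sX(cag)\otimes\sX(cag)$ is the phase
$\chi(ca\,g\cdot e')$, and $\sZ(bg')\otimes\sZ(bg')$ is the phase
$\chi(b\,g'\cdot e)$. By induction over the calls of (3), the real experiment is
therefore equivalent to one in which $h$ stores only offsets and acts as follows.
\begin{itemize}
\item In laps 1 and 3, it tests $s_h'\cdot e'=0$. On success, it applies the
phase $\chi(ca\,g\cdot e')$, and then applies $\sX(c\tilde a)$ to $R$.
\item In laps 2 and 4, it tests $s_h\cdot e=0$. On success, it applies the phase
$\chi(b\,g'\cdot e)$, and then applies $\sZ(\tilde b)$ to $R$.
\item It records the Fourier outcome of $C_h$ as an entry of the new offset.
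\item For an output wire of party $i\ne h$ with true value $v$, it sends
$(\tilde u_{00}+v,\ \tilde u_{0i}+\alpha_iv)$.
\end{itemize}
For an output wire of any honest party $i$, including $h$, write
\begin{align}
(v',v'')=(v+\delta,\ \alpha_iv+\delta').\label{E12}
\end{align}
The pair $(\delta,\delta')$ is the sum formed in (5) with the offset of $h$ in
place of its share. The test in (5) is $\delta'=\alpha_i\delta$, and the output
is $v+\delta$.

The key $K$ now enters only through the tests of $h$ and the phases that
immediately follow them.

\noindent{\bf Step 4}: Removal of the key.

\noindent Each test of $h$ examines a label, namely $e'$, $e$, or
$(\delta,\delta')$. We define the \emph{strict experiment} by two changes. Each
test of $h$ accepts a label only when the original test accepts it for every $K$.
Also, the phases are omitted. The strict experiment does not depend on $K$. Its
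output test for $h$ is $\delta=\delta'=0$, so $h$ never outputs a wrong value in
it.

If the strict test accepts a label, the original test accepts it too, and the
omitted phase is $1$ by Lemma \ref{L1}(ii). If the strict test rejects a label,
the original test accepts it with probability at most $1/q$ over $K$. For $e$ and
$e'$, this is again Lemma \ref{L1}(ii). For $(\delta,\delta')$, it holds because
$\alpha_h$ is uniform.

We compare the experiments by the hybrid argument of \cite{BBBV}. Dilate all
operations, including those of the attacker and the other honest parties, to
isometries. For the $j$-th test, let $V_{K,j}$ be the isometry that writes the
decision into a flag and applies the phase on success. Let $V_j$ be its strict
version. They agree when $h$ has already stopped. Let $B_{K,j}$ project onto the
labels that the original test accepts and the strict test rejects. Then
$V_{K,j}-V_j=(V_{K,j}-V_j)B_{K,j}$ and $\mathbb{E}_KB_{K,j}\le I/q$. Thus, every
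unit vector $\psi$ independent of $K$ satisfies
\begin{align}
\mathbb{E}_K\|(V_{K,j}-V_j)\psi\|
\le2\big(\mathbb{E}_K\|B_{K,j}\psi\|^2\big)^{1/2}\le2q^{-1/2}.\label{E13}
\end{align}
Let $\Psi_{K,j}$ be the final vector when the first $j$ tests are strict and the
others are original. Then
$\|\Psi_{K,j-1}-\Psi_{K,j}\|=\|(V_{K,j}-V_j)\psi_j\|$, where $\psi_j$ is the
vector just before the $j$-th test in the strict experiment. It is independent of
$K$, so \eqref{E13} applies. We sum over $j$ and average over the conditioning in
Step 2. The probability of any event concerning the inputs, the honest outputs,
and the attacker differs between the real and strict experiments by at most
\begin{align}
\eta:=2Sq^{-1/2}.\label{E14}
\end{align}

\noindent{\bf Step 5}: Construction of the simulator.

\noindent The simulator receives the corrupted masks and samples $\omega$. It
replaces the honest broadcasts by uniform elements. Their distribution is exact,
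because the honest masks are uniform and independent of $\omega$. It computes the
corrupted inputs from their masks and broadcasts, and submits them to the trusted
party.

It then runs the strict experiment. It plays $h$ with offsets, and plays the
other honest parties with their data from $\omega$. Steps (2)--(4) of the
protocol require neither $K$ nor any true value. In (5), a message from $h$ to a
corrupted party requires only an output of that party, which the trusted party
supplies. For an honest party $i$, the simulator computes $(\delta,\delta')$ in
\eqref{E12}. It releases the output of $i$ when all its tests pass, where the
test is $\delta'=\alpha_i\delta$ for $i\ne h$ and $\delta=\delta'=0$ for $i=h$.

The resulting ideal experiment coincides with the strict experiment unless an
honest party $i\ne h$ outputs a wrong value in the latter. By Step 4, $h$ outputs
a wrong value in the real experiment with probability at most $\eta$. Since $h$
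was an arbitrary honest party, this bound holds for each honest party. Using Step
4 once more, we find that the exceptional event has probability at most
$(N-1)\eta+\eta$ in the strict experiment. Hence, Condition (B) holds with error
$(N+1)\eta$. By \eqref{E10} and \eqref{E14}, this is \eqref{E4}.

\noindent{\bf Step 6}: The source.

\noindent Let the source draw all masks uniformly, run $\cD$, and give each party
its own masks and its output from $\cD$. The same simulator works after drawing
the corrupted masks itself. There are at most $n/\lambda+N$ masks, which gives
the stated length. The controlled displacements are $\bF_2$-linear, so all
unitaries in the protocol are Clifford operations.

For $N=2$, the variable $U_1$ is determined by $U_2$, the masks of party 1,
$(\alpha_1,\Gamma_{11})$, and $(p_1,p_1')$. Since $d=5$, we have
$H(U_1|U_2)\le(n_1+\lambda)+2\lambda+10\lambda$. Adding the symmetric bound gives
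$\Delta\le n+26\lambda$.\fin

\subsection{Proof of Theorem \ref{T3}}
We use the protocol twice. A run over a small field plays the dealer for a run
over a large field.

\noindent{\bf Step 1}: A bound that depends on $\log T$.

\noindent Take $\lambda=O(\kappa+\log T)$ in \eqref{E4}, and realize $\cD$ by
Lemma \ref{L3}. By Proposition \ref{P1} and $n\le T$, every circuit of size $T$
is $2^{-\kappa-1}$-securely computed with
\begin{align}
O(n)+\poly(\kappa,\log T)\label{E15}
\end{align}
OTs, by a protocol of size $\poly(T,\kappa)$.

\noindent{\bf Step 2}: Reduction to $\log T=O(n)$.

\noindent Suppose that $T>2^n$. Each $f_i$ takes at most $2^n$ values. Replace
its value by its $n$-bit index in a public list of these values. The index and
the value determine each other, so security is unaffected. By table lookup, the
new function has a circuit of size $2^{O(n)}\le\poly(T)$. Each party decodes its
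index locally with a circuit of size $\poly(T)$. Thus, we may assume that
$\log T=O(n)$.

\noindent{\bf Step 3}: Realization of the dealer by the protocol itself.

\noindent Choose $\lambda=\Theta(n+\kappa)$, independently of $f$, so that
\eqref{E4} is at most $2^{-\kappa-1}$. For this $\lambda$, the dealer $\cD$ has
$O(n+\kappa)$ input bits and random bits, and has a circuit of size
$\poly(n+\kappa)$. We make it deterministic by taking its random bits to be the
XOR of uniform strings supplied by all parties. One honest string makes this XOR
uniform and hidden. We compute this deterministic function by Step 1. By
\eqref{E15}, the number of OTs is
\begin{align}
O(n+\kappa)+\poly(\kappa,\log(n+\kappa))=O(n)+\poly(\kappa),
\end{align}
where we used $\kappa^c(\log n)^c\le\kappa^{2c}+(\log n)^{2c}$. This computation
involves neither $f$ nor its inputs. By Proposition \ref{P1}, the total error is
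at most $2^{-\kappa}$.\fin

\subsection{Proofs of Lemmas \ref{L1} and \ref{L2}}\label{S6E}
\noindent{\it Proof of Lemma \ref{L1}:}
The shares of the parties other than $h$ are uniform and independent of all keys
and masks. The variables
\begin{align}
\alpha_1,\ldots,\alpha_N,\qquad \Gamma_{jk}\ (j\ne h,\ 1\le k\le N),\qquad
\Gamma'_{hj}\ (j\ne h),\qquad\Gamma_{hh}
\end{align}
are independent and uniform. For $j\ne h$, the vectors $s_j$ and $s_j'$ are
functions of those other than $\alpha_h$ and $\Gamma_{hh}$. The pair $(p_h,p_h')$
enters $\omega$ only through $\tau_j$ and $\tau_j'$ for $j<h$. Given the rest of
$\omega$, these reveal exactly $s_j\cdot p_h$ and $s_j'\cdot p_h'$. This proves
(i).

For $j\ne h$, we have $\Gamma'_{jh}=\Gamma_{jh}+\alpha_j\alpha_h$, and $\omega$
determines $\Gamma_{jh}$ and $\alpha_j$. Put $g_1=(0,{\bf 1}_h,0)$, and let $g_0$
be $g$ with $\alpha_h$ replaced by $0$. Then
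\begin{align}
s_h'=s_*+\alpha_hg_0+\Gamma'_{hh}g_1,\qquad g=g_0+\alpha_hg_1,
\end{align}
where $s_*$, $g_0$, and $g_1$ are determined by $\omega$. The pair
$(\alpha_h,\Gamma'_{hh})$ is uniform on $\bF^2$, and $s_h'\cdot e'$ is an affine
function of it. If this function is not identically zero, it vanishes with
probability at most $1/q$. Otherwise, $g_0\cdot e'=g_1\cdot e'=0$, and so
$g\cdot e'=0$ for every $K$. For $s_h$ and $g'$, the same argument applies with
the last two blocks of coordinates exchanged, using
$\Gamma_{hj}=\Gamma'_{hj}+\alpha_h\alpha_j$.\fin

\noindent{\it Proof of Lemma \ref{L2}:}
The operators $\sX(a)\sZ(b)$ form an orthogonal basis for the Hilbert--Schmidt
inner product. Conjugation by $\sX(p)\sZ(p')$ multiplies $\sX(a)\sZ(b)$ by
$\chi(b\cdot p+a\cdot p')$. The average of this factor is $1$ when $b\in{\cal S}$
and $a\in{\cal S}'$, and is $0$ otherwise. So the channel is the orthogonal
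projection onto the span of these commuting operators. The joint eigenprojections
$P$ form an orthogonal basis of that span, which gives the formula.\fin

\subsection{Proof of Lemma \ref{L3}}\label{S6F}
To apply Proposition \ref{P2}, we need a circuit whose size is linear in $n$. We
obtain it by moving the linear parts of the field multiplications outside the
circuit. The consistency test below adapts the linear-size hashing of
\cite{IKOS}.

\noindent{\bf Step 1}: Preparation.

\noindent We use two known facts. First \cite{CC,Ballet}, there are
$\ell=O(\lambda)$ and $\bF_2$-linear maps $L_1,L_2:\bF\to\bF_2^\ell$ and
$L_3:\bF_2^\ell\to\bF$ such that
\begin{align}
ab=L_3(L_1(a)*L_2(b))\quad\hbox{for all }a,b\in\bF,\label{E16}
\end{align}
where $*$ is the coordinatewise product. Taking $a=1$ shows that $L_2$ is
injective and $L_3$ is surjective. Second \cite{Spielman}, there are binary
linear codes with constant rate and constant relative distance $\delta_0>0$ whose
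encoders have linear size and logarithmic depth.

\noindent{\bf Step 2}: The circuit.

\noindent Let $t\le n/\lambda+N$ be the number of masks. For each mask $r$, its
owner inputs the row $L_2(r)$. These rows form a $t\times\ell$ binary matrix $Y$.
The random bits of the circuit are the XOR of strings supplied by all parties.

The circuit first tests that all rows of $Y$ lie in the image of $L_2$. Put
$B=\lceil2\lambda/\delta_0\rceil$. After padding with zeros, it encodes each
column of $Y$ by the above code, with a length $t'$ such that
$B\le t'=O(t+\lambda)$. It divides the $t'$ resulting rows into $B$ groups of at
most $2t'/B$ rows. In each group, it sums a uniformly random subset of the rows.
If one of the $B$ sums is outside the image of $L_2$, it outputs only a failure
symbol, and all parties stop.

Otherwise, the circuit generates the keys and the sharing of $1$ as $\cD$ does.
For each row $y$ of $Y$ and each $(k,l)$, it also outputs uniform additive shares
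of $L_1(\alpha_k\alpha_l)*y$. Each party applies $L_3$ to these shares locally.
The vectors $L_1(\alpha_k\alpha_l)$ are computed only once. Hence, the circuit
has size $O(t\ell)+\poly(\lambda)=O(n)+\poly(\lambda)$ and depth
$\poly(\lambda,\log n)$.

\noindent{\bf Step 3}: Security.

\noindent Suppose that some row of $Y$ is outside the image of $L_2$. Choose a
linear functional that vanishes on this image but not on that row. Its values on
the $t'$ encoded rows form a nonzero codeword. So it is nonzero on at least
$\delta_0t'$ rows, which meet at least $\delta_0B/2\ge\lambda$ groups. On the sum
from each such group, it is nonzero with probability $1/2$, independently. Thus,
the test passes with probability at most $2^{-\lambda}$. In this case, the
simulator returns the failure symbol.

If all rows are in the image, the test always passes. The simulator decodes the
corrupted masks and submits them to $\cD$. By \eqref{E16} and the surjectivity of
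$L_3$, the parties obtain uniform sharings of the masks. The binary shares of the
corrupted parties are uniform preimages under $L_3$ of their field shares, so the
simulator reproduces them exactly. Finally, we evaluate the circuit by
Proposition \ref{P2} with error $2^{-\lambda}$, and apply Proposition
\ref{P1}.\fin

\section{Conclusion}
We have determined the order of the noise needed for secure computation among
parties with quantum links. It is linear in the input length, as it is for
commitment, and it does not depend on the complexity of the function. For
separated two-party functions with circuits of subexponential size, we have also
determined the leading constant of the required source entropy.

Several problems remain. For a given channel, our upper and lower bounds differ
by a constant factor. Our protocol saves noise but not noiseless communication,
since the numbers of rounds and transmitted qubits grow with $T$. The proof
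treats static corruption and classical inputs. Finally, the reuse of the register
relies on the disturbance caused by reading it, so our method does not decide
whether classical protocols can attain a linear bound.

\end{document}
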